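\documentclass{llncs}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\title{Streaming Pattern Matching in Logarithmic Space with Short Signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
The \textit{streaming pattern matching problem} is to read a pattern $P$ of length $m$ and then a text, one symbol at a time, and to tell after each text symbol whether an occurrence of $P$ has just ended. When each answer must be correct with constant probability, the known space bounds are $\Omega(\lg m)$ and $O(\lg^2 m)$ bits. This gap was posed as an open problem in 2011.

We show that the space complexity is $\Theta(\lg m)$ bits. The optimal algorithm is non-uniform: it consults a fixed table that depends on neither the pattern nor the text. We also give a uniform algorithm using $O(\lg m\lg\lg m)$ bits. For texts of length $O(m)$, the same bounds suffice to get all answers right simultaneously with constant probability.

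The results come from a locally consistent parse, like that of a signature grammar, in which a signature has only a constant number of bits on average.
\end{abstract}

\section{Introduction}

A streaming algorithm sees its input once and pays for every bit it remembers. In the \textit{streaming pattern matching problem} the input is a pattern $P$ of length $m$ followed by a text $T$ of length $n$. After each symbol of $T$ we must say whether the text read so far ends with $P$. Neither string can be read again.

Porat and Porat \cite{PP} showed that $O(\lg m\lg n)$ bits suffice with high probability. Breslauer and Galil \cite{BG} reached the same space with constant time per symbol and one-sided error. Erg\"un et al. \cite{EJS} gave a version without offline preprocessing and used it to find the period of a periodic stream in $O(\lg^2 n)$ bits. These algorithms and their ideas underlie streaming solutions for many harder matching problems, see e.g. \cite{CKP,JPS}. They all keep a position and a fingerprint for each of about $\lg m$ prefixes of $P$, so they use $\Omega(\lg^2 m)$ bits even if a constant error probability is acceptable.

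Clifford, Jalsenius, Porat and Sach \cite{CJPS} studied the space needed when each answer must be correct with constant probability. For exact matching they gave bounds of $\Omega(\lg m)$ and $O(\lg^2 m)$ bits and left the gap open \cite[Sect.~10]{CJPS}. To our knowledge neither bound has been improved in their model. We close the gap. Table~\ref{tab} compares the bounds.

\begin{table}
\centering
\caption{Space in bits for streaming pattern matching, where $\lambda=\lg\frac{n}{\epsilon m}$. Bounds marked by \dag\ use a fixed table.}
\label{tab}
\begin{tabular}{l|l|l}
Source & Space & Guarantee\\ \hline
\cite{PP,BG,EJS} & $O(\lg m\lg n)$ & all answers, high probability\\
Clifford et al. \cite{CJPS} & $\Omega(\lg m)$ and $O(\lg^2 m)$ & each answer, probability $2/3$\\
\textbf{Theorem 1 (1)} & $O(\lg m)^\dag$ & each answer, probability $2/3$\\
\textbf{Theorem 1 (2)} & $O(\lg m\lg\lg m)$ & each answer, probability $2/3$\\
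\textbf{Theorem 2 (1)} & $O(\lambda\lg m)^\dag$ & all answers, probability $1-\epsilon$\\
\textbf{Theorem 2 (2)} & $O((\lambda+\lg\lg m)\lg m)$ & all answers, probability $1-\epsilon$
\end{tabular}
\end{table}

\subsection{Our Results}

Our space bounds count everything the algorithm remembers, including its random choices and its knowledge of $P$. They also hold while $P$ is being read. A \textit{fixed table} is a read-only string of $m^{O(1)}$ bits that is part of the program. It depends only on $m$, the alphabet and the error probability.

\begin{theorem}\label{thm:main}
For a pattern of length $m$ over an alphabet of size $m^{O(1)}$ and a text of any length, streaming pattern matching can be solved so that each answer is correct with probability at least $2/3$, using
\begin{enumerate}
\item[(1)] $O(\lg m)$ bits and a fixed table, or
\item[(2)] $O(\lg m\lg\lg m)$ bits and no table.
\end{enumerate}
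\end{theorem}

The lower bound of \cite{CJPS} comes from the private-coin communication complexity of equality, so it also holds for algorithms with a fixed table. Hence (1) is optimal. We prove that a suitable table exists by a probabilistic argument. We do not know whether a uniform algorithm can avoid the factor $\lg\lg m$.

We in fact control all the answers at once.

\begin{theorem}\label{thm:general}
Let $n\ge m$, $0<\epsilon\le 1/2$ and $\lambda=\lg\frac{n}{\epsilon m}$. For a pattern of length $m$ and a text of length at most $n$ over an alphabet of size $m^{O(1)}$, streaming pattern matching can be solved so that all answers are correct with probability at least $1-\epsilon$, using
\begin{enumerate}
\item[(1)] $O(\lambda\lg m)$ bits and a fixed table, or
\item[(2)] $O((\lambda+\lg\lg m)\lg m)$ bits and no table.
\end{enumerate}
The time per symbol is polylogarithmic in $n/\epsilon$.
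\end{theorem}

Both bounds are $o(\lg^2m)$ whenever $\lambda=o(\lg m)$. For polynomially small $\epsilon$ they coincide with the bound of \cite{PP}. Our error is two-sided.

Theorem~\ref{thm:main} follows by applying Theorem~\ref{thm:general} to the substrings of $T$ of length $2m$ that start at multiples of $m$. The pattern is processed once, and at most two searches are active at a time. Theorem~\ref{thm:general} follows from Lemmas~\ref{lem:length}, \ref{lem:labels}, \ref{lem:match} and~\ref{lem:onepass}. We also obtain the following.

\begin{theorem}\label{thm:period}
Given a stream of known length $n$ over an alphabet of size $n^{O(1)}$, we can with probability at least $2/3$ decide whether its shortest period is at most $n/3$, and if so find it. This takes one pass and $O(\lg n)$ bits with a fixed table, or $O(\lg n\lg\lg n)$ bits without.
\end{theorem}

\subsection{Technical Overview}

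We start from the idea behind the compressed index of Christiansen and Ettienne \cite{CE}, which builds on the signatures of Mehlhorn et al. \cite{MSU}; see also \cite{SV}. A string is parsed level by level into blocks, and each block is replaced by a signature. All occurrences of $P$ are then parsed alike, except for a constant number of nodes at the ends of each level. A search therefore has to consider only $O(1)$ places per level. Our aim is to spend $O(1)$ \emph{bits} on each of them. With signatures this short, collisions occur everywhere, and three changes are needed.

First, we let the pattern choose the parsing rule. On each level we cut after every occurrence of the pattern's first run of signatures together with the signature that ends the run. Cutting at the occurrences of a prefix is familiar from return words \cite{Durand}, and thinning out candidates by a test derived from the pattern goes back to Vishkin \cite{Vishkin}. The benefit here is that a level has to tell only two specific blocks apart. Other collisions create extra cuts, but they do so in the same way in every occurrence of $P$.

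Second, hashing a block requires knowing the position inside it, and we cannot afford a position for every level. We use a single clock of $O(\lg m)$ bits whose low digits are reset at cuts. It provides addresses inside the current blocks of all levels at once.

Third, we verify occurrences with randomness that has no influence on the parse. Once the parse is fixed, a false occurrence contains a fixed wrong block, and one short check catches it. The error therefore does not add up over the levels.

\section{Preliminaries}

We write $S(i,j]$ for $S[i+1]\ldots S[j]$. The \textit{times} of $S$ are $0,\ldots,|S|$, where time $t$ is the moment after $S[t]$ is read. We say that $P$ occurs at \textit{offset} $c$ if $S(c,c+m]=P$. The alphabet is $\Sigma=\{0,\ldots,|\Sigma|-1\}$, and $m\ge2$, $n$ and $\epsilon$ are known in advance. Fields of varying length are stored with self-delimiting codes.

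A \textit{run} is a maximal stretch of equal symbols. Consider a sequence of at most $e$ symbols of $b$ bits each that has at most three runs. We can store it, and test whether a stream ends with it, in $O(b+\lg e)$ bits. It suffices to keep the last three runs of the stream with their lengths capped at $e$. We call this a \textit{run matcher}.

A $w$-bit \textit{fingerprint} \cite{KR} of a string $X$ is $\phi(X)=\rho^{|X|}+\sum_i X[i]\rho^{|X|-i}$, where $\rho$ is a random nonzero element of $\mathrm{GF}(2^w)$. Two different strings of length at most $L$ collide with probability at most $L/(2^w-1)$. Fingerprints can be computed in a stream using $O(w)$ bits. Given the lengths, any two of $\phi(X)$, $\phi(Y)$ and $\phi(XY)$ determine the third. We round $w$ up to the form $2\cdot3^i$, for which $x^w+x^{w/2}+1$ is irreducible, so the fields are explicit.

\section{Signature Parsing}

The parse has levels $0,\ldots,h$. Its parameters are derived from $P$, but it can be applied to any string $S$. Level $g$ marks some times of $S$ as \textit{$g$-cuts} and some as \textit{$g$-ticks}. Every time is a $0$-cut and a $0$-tick. A \textit{$g$-block} is the part $S(p,p']$ between two consecutive $g$-cuts. Two blocks are called equal if they spell the same string.

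\subsection{Construction}

We maintain a number $\sigma_g$ that will bound the distance between $g$-cuts from below. Initially $\sigma_0=1$.

Suppose levels $0,\ldots,g-1$ have been built, so that $g$-cuts are defined. Let $p_0<\dots<p_q$ be the $g$-cuts of $P$, and let $X_1,\ldots,X_q$ be its $g$-blocks. If these blocks are all equal, in particular if $q\le1$, we set $h=g$ and stop. Otherwise define $e=e_g$ by $X_1=\dots=X_e\ne X_{e+1}$, put $\Delta_g=p_{e+1}-p_0$, and build level $g$ as follows.

\begin{enumerate}
\item \textbf{Sizes.} The \textit{size} of a $g$-block $S(p,p']$ is the number of $(g-1)$-ticks in $(p,p']$. A $0$-block has size 1. Let $s_g\ge e+1$ be the total size of $X_1,\ldots,X_{e+1}$. Let $R_g$ be the least power of two that is at least $\max(s_g,s_{g-1})$, where $s_{-1}=1$. A $g$-block is \textit{small} if its size is at most $R_g$.

\item \textbf{Ticks.} For $g\ge1$, the first $g$-tick of $S$ is its first $g$-cut. A later $(g-1)$-tick is a $g$-tick if it is a $g$-cut or if it is the $R_g$-th $(g-1)$-tick after the previous $g$-tick. The \textit{digit} $d_g(t)<R_g$ is the number of $(g-1)$-ticks in $(t',t]$, where $t'\le t$ is the latest $g$-tick.

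\item \textbf{Features.} A $g$-block $S(p,p']$ has one \textit{feature}
\[ (d_g(t-1),\ldots,d_1(t-1),S[t]) \]
for each $t\in(p,p']$. We identify it with the integer
\[ S[t]+|\Sigma|\,(d_1+R_1d_2+\dots+R_1\cdots R_{g-1}d_g). \]

\item \textbf{Length bits.} The level is \textit{stretched} if $\Delta_g^2>16m(e+1)\sigma_g$. If it is not stretched, every block has length bit 0 and $\sigma_{g+1}=(e+1)\sigma_g$.

If it is stretched, put $\sigma_{g+1}=\Delta_g/8$. Let $Z=X_1$ if $e|X_1|\ge|X_{e+1}|$, and $Z=X_{e+1}$ otherwise. Let $L$ be the largest power of two not exceeding $|Z|$. Since $\Delta_g\le m$, we have $|Z|\ge\Delta_g/(2e)>8$. Let $\delta\le L/2$ be the largest power of two not exceeding $\max(1,\epsilon L^3/(16m^2))$. Draw an integer $\theta\in(L/(2\delta),L/\delta]$ uniformly at random. The length bit of $S(p,p']$ is 1 if and only if $(p,p']$ contains at least $\theta$ multiples of $\delta$.

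This bit is 1 for lengths at least $\theta\delta$ and 0 for lengths at most $(\theta-1)\delta$. Blocks of any other length are \textit{ambiguous}.

\item \textbf{Labels.} We choose a random function that gives each $g$-block a \textit{label}. The label may depend only on the symbols of the block and on the cuts and ticks of levels at most $g$ inside it, taken relative to its start. Section~\ref{sec:labels} gives two ways to choose this function.

\item \textbf{Cuts.} The \textit{signature} of a $g$-block consists of its size capped at $R_g+1$, its length bit and its label. Let $\alpha$ and $\beta$ be the signatures of $X_1$ and $X_{e+1}$. We call $\alpha^e\beta$ the \textit{rule} of the level. A $g$-cut is a $(g+1)$-cut if the signatures of the $e+1$ blocks before it spell the rule.
\end{enumerate}

By induction every $g$-cut is a $g$-tick. Level $g$ \textit{succeeds} if no $g$-block of $P$ is ambiguous and the labels of $X_1$ and $X_{e+1}$ differ. Otherwise the construction \textit{fails} and ends.

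On a successful level $\alpha\ne\beta$, so two occurrences of the rule never share a block. In particular, every $(g+1)$-block contains a whole occurrence of the rule.

\subsection{Properties of the Parse}

We first show that equal strings are parsed alike once they start at cuts.

\begin{lemma}\label{lem:cons}
Suppose levels $0,\ldots,g-1$ succeeded. Let $p$ be a $g$-cut of $P$ and $p'$ a $g$-cut of $S$ with $P(p,p+x]=S(p',p'+x]$. For every $i\le g$, the shift by $p'-p$ is a bijection between the $i$-cuts in $[p,p+x]$ and those in $[p',p'+x]$. If level $i$ succeeded, the same holds for the $i$-ticks, and corresponding $i$-blocks have the same features and signature.
\end{lemma}

\begin{proof}
We use induction on $i$. The $0$-cuts correspond. Suppose the $i$-cuts correspond and the claim holds below level $i$. Both intervals begin with an $i$-tick, so by step 2 their $i$-ticks correspond. Hence corresponding blocks have the same size, features and label. Their length bits agree because the block in $P$ is not ambiguous.

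If $i<g$, an occurrence of the rule of level $i$ ends at $p$, and another ends at $p'$. Later occurrences share no block with these, so they use only blocks after $p$ and $p'$. Thus the $(i+1)$-cuts correspond. \qed
\end{proof}

\begin{lemma}\label{lem:sync}
Suppose levels $0,\ldots,g-1$ succeeded, and let $\ell_g=\Delta_0+\dots+\Delta_{g-1}$. Then $\ell_g$ is the first $g$-cut of $P$. If $P$ occurs in $S$ at offset $c$, then $c+\ell_g$ is a $g$-cut of $S$.
\end{lemma}

\begin{proof}
This is clear for $g=0$. Assume it for $g$, and let level $g$ succeed. By Lemma~\ref{lem:cons} with $S=P$, the blocks $X_1,\ldots,X_e$ all have signature $\alpha$. So the first $(g+1)$-cut of $P$ is $p_{e+1}=\ell_{g+1}$. By Lemma~\ref{lem:cons} with $p=\ell_g$ and $p'=c+\ell_g$, the rule also ends at time $c+\ell_{g+1}$ in $S$. \qed
\end{proof}

Next we bound the height of the parse and the size of the clock.

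\begin{lemma}\label{lem:size}
Suppose levels $0,\ldots,g-1$ succeeded.
\begin{enumerate}
\item[(i)] Consecutive $g$-cuts of any string are at least $\sigma_g$ apart, and $2^g\le\sigma_g\le m$.
\item[(ii)] $\ell_g\le14\sqrt{m\sigma_g}$.
\item[(iii)] If the construction does not stop at $g$, then $g+1\le\lg m$ and $R_0\cdots R_g\le m^9$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We show by induction that an occurrence of the rule of a level $i<g$ spans at least $\sigma_{i+1}$ symbols. This is immediate if the level is not stretched. If it is stretched, $Z$ has length bit 1, and any block with length bit 1 is longer than $L/2\ge|Z|/4$. The copies of $Z$ make up at least half of $X_1\cdots X_{e+1}$, so the occurrence spans at least $\Delta_i/8$ symbols. In both cases $2\sigma_i\le\sigma_{i+1}\le\Delta_i\le m$.

(ii) In both cases $\Delta_i^2\le16m\sigma_{i+1}$. Since the numbers $\sigma_i$ at least double, $\ell_g\le4\sqrt{m\sigma_g}/(1-2^{-1/2})\le14\sqrt{m\sigma_g}$.

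(iii) We have $2^{g+1}\le2\sigma_g\le\Delta_g\le m$. Let $N_i$ be the number of $i$-ticks of $P$ in $(0,m]$, and put $N_{-1}=m$. Fix $i<g$. The occurrences of the rule of level $i$ are disjoint and have total size $s_i$ each, so $P$ has at most $N_{i-1}/s_i$ cuts of level $i+1$. The number of other $(i+1)$-ticks is at most $N_i/R_{i+1}\le N_{i-1}/s_i$. Thus $1\le N_{i+1}\le2N_{i-1}/s_i$, and
\[ s_0\cdots s_{g-1}\le\prod_{i<g}\frac{2N_{i-1}}{N_{i+1}}\le2^gm^2\le m^3 . \]
Since $s_g\le m$ and $R_i\le2s_is_{i-1}$, we get $R_0\cdots R_g\le2^{g+1}m^8\le m^9$. \qed
\end{proof}

In particular all features are smaller than $D=m^{10}|\Sigma|$.

\begin{lemma}\label{lem:feat}
The features of a small $g$-block are distinct, and their set determines the string that the block spells.
\end{lemma}

\begin{proof}
A small block $S(p,p']$ has no $g$-tick strictly between $p$ and $p'$. For $p<t<p'$, let $i<g$ be the highest level on which $t$ is a tick. At time $t$ the digit $d_{i+1}$ grows by one and the digits $d_{i+2},\ldots,d_g$ stay the same. So $(d_g,\ldots,d_1)$ increases lexicographically through the block, and sorting the features lists the symbols in order. \qed
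\end{proof}

\begin{lemma}\label{lem:length}
The construction meets an ambiguous block of $P$ with probability at most $\epsilon/4$. Given the current time, the length bits of all levels can be computed in a stream using $O(\lg m\lg(1/\epsilon))$ bits, including their parameters.
\end{lemma}

\begin{proof}
Consider a stretched level $g$ and fix all earlier choices. If $\delta=1$, no block is ambiguous. Otherwise, $P$ has at most $2m/L$ blocks longer than $L/2$, and each is ambiguous for at most one of the $L/(2\delta)$ values of $\theta$. The probability of an ambiguous block is thus at most $4m\delta/L^2\le\epsilon\Delta_g/(4m)$. The numbers $\Delta_g$ sum to at most $m$ in every execution, which proves the first claim.

A stretched level stores $\theta$, a counter capped at $\theta$, and the number $\lceil\lg m\rceil-\lg\delta$. We have $\theta\le m/\delta\le32(m/L)^3/\epsilon$, and
\[ \frac mL\le\frac{4em}{\Delta_g}<\frac{\Delta_g}{4\sigma_g}=\frac{2\sigma_{g+1}}{\sigma_g}. \]
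So the level takes $O(\lg(\sigma_{g+1}/\sigma_g)+\lg(1/\epsilon))$ bits. The first terms telescope, and there are at most $\lg m$ levels. \qed
\end{proof}

\section{Short Labels}\label{sec:labels}

We now choose the labels. This is the only place where the two parts of Theorem~\ref{thm:general} differ. The \textit{cost} of a labeling is the space needed to store its parameters, compute labels in a stream, and keep $O(1)$ labels per level.

\begin{lemma}\label{lem:labels}
There are labelings that cause a failure with probability at most $\epsilon/4$ and have cost
\begin{enumerate}
\item[(1)] $O(\lg m\lg(1/\epsilon))$ with a fixed table, or
\item[(2)] $O(\lg m\,(\lg\lg m+\lg(1/\epsilon)))$ without a table.
\end{enumerate}
\end{lemma}

\subsection{Labels from a Table}

If $\epsilon<8/m$ then (1) follows from (2), so assume $\epsilon\ge8/m$. Let $k=\lfloor\lg m\rfloor$. Suppose first that we have a random array $H$ with an independent uniform $8k$-bit entry $H[g,f]$ for all $g\le k$ and $f<D$. For a $g$-block $X$, let $H(X)$ be the exclusive or of $H[g,f]$ over its features $f$.

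Let $j_g$ be the first position in which $H(X_1)$ and $H(X_{e+1})$ differ. The label of a $g$-block $X$ is bit $j_g$ of $H(X)$. We declare a failure if $j_g$ does not exist or if $j_0+\dots+j_g>8k$. Each level needs a one-bit accumulator, and the numbers $j_g$ take $O(k)$ bits in unary.

The blocks $X_1$ and $X_{e+1}$ are small and different, and their features are determined by the lower levels. By Lemma~\ref{lem:feat}, $H(X_1)\oplus H(X_{e+1})$ is therefore uniform given all earlier choices. Reading it up to its first 1, level after level, gives a sequence of fair coin flips. At most $k$ levels are built, so a failure requires fewer than $k$ ones among $8k$ flips. By Hoeffding's inequality this has probability at most $\exp(-9k/4)\le1/m$.

We remove the random array by the argument of Newman \cite{Newman}. Draw $N=\lceil m^3\lg|\Sigma|\rceil$ arrays independently. For a fixed $P$, consider the probability of a label failure, taken over the choices of $\theta$ and averaged over these arrays. By Hoeffding's inequality this average exceeds $2/m$ with probability at most $\exp(-2N/m^2)<|\Sigma|^{-m}$. Hence some list of $N$ arrays has average at most $2/m\le\epsilon/4$ for every pattern. This list is the fixed table. The algorithm picks one array at random and stores its $O(\lg m)$-bit index. This proves (1).

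\subsection{Labels without a Table}

Here the levels get labels of different widths, and each level hashes the labels of an earlier, wider level.

Choose $J$ with $2^J=O(\lg m)$ and $2^J>\max(9\lg m,\lg|\Sigma|)$. Let $x_g=\lg(R_0\cdots R_g)$. These are increasing integers bounded by $9\lg m$. Level 0 has \textit{rank} $J$. The rank of a level $g\ge1$ is the largest $j$ such that $(x_{g-1},x_g]$ contains a multiple of $2^j$, so it is less than $J$. The \textit{parent} of $g$ is the last earlier level of larger rank.

The label of a $0$-block is its symbol. Let $g\ge1$ have rank $j$ and parent $\pi$. A $g$-block is a concatenation of $\pi$-blocks. Its label is a fingerprint of the bit string formed by their labels. This fingerprint uses fresh randomness and has $w_j=\Theta(2^j+\lg\lg m+\lg(1/\epsilon))$ bits. At most $9\lg m/2^j$ levels have rank $j<J$, and at most $\lg m$ levels are built in all. The total cost is therefore as claimed in (2).

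Let $K_j=2\cdot2^{2^{j+1}}$. Consider the $g$-blocks of $P$ that lie within the first $K_j$ $\pi$-blocks after $\ell_g$. Call $g$ \textit{faithful} if no two of them have different bit strings but the same label. The rank of $g$ and these bit strings are determined by the lower levels. There are at most $K_j$ strings, each of length at most $K_jW$, where $W=O(\lg(m/\epsilon))$ is the largest label width. So $g$ is unfaithful with probability at most $K_j^3W/(2^{w_j}-1)$. This is at most $\epsilon/(4\lg m)$ if the constant in $w_j$ is large enough. Thus all levels are faithful with probability at least $1-\epsilon/4$.

It remains to show that the labels of a level $i$ cannot fail if the levels up to $i$ are faithful. Write $\ell_{i+1}=\ell_i+\Delta_i$ and follow parents from $i$ down to 0. Let $g\ge1$ be on this chain, with rank $j$ and parent $\pi$. All levels in $(\pi,i]$ have rank at most $j$. So $(x_\pi,x_i]$ contains no multiple of $2^{j+1}$, and $R_{\pi+1}\cdots R_i\le K_j/2$.

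For $g\le y\le i$, the interval $(\ell_y,\ell_{y+1}]$ has $s_y\le R_y$ ticks of level $y-1$. By step 2 it has at most $R_{\pi+1}\cdots R_y$ ticks of level $\pi$. These bounds at least double with $y$, so $P(\ell_g,\ell_{i+1}]$ consists of at most $K_j$ $\pi$-blocks.

Faithfulness now gives the following implication for the blocks inside $P(\ell_i,\ell_{i+1}]$. If $\pi$-blocks with equal labels are equal, then $g$-blocks with equal labels are equal. The premise holds on level 0, so the conclusion holds on level $i$. In particular $X_1$ and $X_{e+1}$ get different labels. This proves (2).

\section{Matching}

In this section we assume that the construction succeeded, and we fix its random choices. Let $\phi$ be an independent fingerprint of $O(\lg(n/\epsilon))$ bits. We choose the width so that $\phi$ is collision-free on the substrings of $P$ and $T$ with probability at least $1-\epsilon/4$, and we assume below that it is.

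\begin{lemma}\label{lem:match}
We can scan $T$ using $O(\lambda\lg m)$ bits in addition to the cost of the labeling. Every occurrence of $P$ is reported, and with probability at least $1-\epsilon/4$ nothing else is reported.
\end{lemma}

\subsection{Data Structure}

Let $b=\lceil\lambda\rceil+C$ for a sufficiently large constant $C$. Take $w=O(b+\lg m)$ with $2^w\ge2^bD$. Draw $r,u\in\mathrm{GF}(2^w)$ uniformly and independently of all other choices. The \textit{check} of a $g$-block, for $g<h$, consists of the first $b$ bits of $u\sum_f r^f$, where $f$ ranges over its features. This is a standard small-bias construction \cite{AGHP}. It is additive over the features, so a $b$-bit accumulator computes it.

For two small $g$-blocks that are not equal, Lemma~\ref{lem:feat} shows that the two sums are different polynomials in $r$. Their checks thus agree with probability at most
\begin{equation}\label{eq:check}
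D/2^w+2^{-b}\le2^{1-b}.
\end{equation}

Each $g$-cut carries a bit called its \textit{$g$-flag}, which is meant to say that $P(0,\ell_g]$ ends there. All $0$-flags are 1. The \textit{record} of a $(g+1)$-cut describes the $e_g+1$ $g$-blocks before it. It lists their checks and the $g$-flags of the cuts at which they start. The $(g+1)$-flag of the cut is 1 if and only if its record equals the record of the cut $\ell_{g+1}$ of $P$. In particular, the $g$-flag of $\ell_g$ in $P$ is always 1.

On the top level, let $p_0<\dots<p_q$ be the $h$-cuts of $P$. All $h$-blocks of $P$ spell the same string $X$, which we take to be empty if $q=0$. So
\[ P=P(0,\ell_h]\,X^q\,Y,\qquad\text{where } Y=P(p_q,m]. \]
We store the following.
\begin{itemize}
\item For each $g<h$, the parameters and the rule of level $g$, and the record of $\ell_{g+1}$.
\item The number $q$, the fingerprints $\phi(X)$ and $\phi(Y)$, and the $h$-flags of $p_0,\ldots,p_q$.
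\end{itemize}

\subsection{Searching}

A level is idle until its first cut. From then on, each level below $h$ maintains its digit, and the size, length counter, label and check of its unfinished block. When a symbol arrives, we first add its features to the accumulators, using the old digits. We then go through the levels from the bottom up and determine the ticks, cuts and flags at the new time. Rules and records are compared by run matchers. On level $h$ we maintain the fingerprint of the text since the last $h$-cut.

Let $t_0<\dots<t_q\le t$ be the last $q+1$ $h$-cuts at time $t$. We call $t$ a \textit{candidate} if these cuts exist, the $q$ blocks between them equal $X$, and $T(t_q,t]=Y$. The cut $t_0$ is its \textit{anchor}. We recognize candidates using $\phi$ and a counter of consecutive blocks equal to $X$. We report a candidate if the $h$-flags of $t_0,\ldots,t_q$ equal those of $p_0,\ldots,p_q$, which we also test with a run matcher.

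\subsection{Correctness}

\begin{lemma}\label{lem:flags}
Let $g\le h$.
\begin{enumerate}
\item[(i)] In the setting of Lemma~\ref{lem:cons}, corresponding $g$-cuts have the same $g$-flag if they are preceded by at least two $g$-blocks within the intervals.
\item[(ii)] If $P$ occurs in $T$ at offset $c$ and $p$ is a $g$-cut of $P$, then $c+p$ is a $g$-cut of $T$ with the same $g$-flag.
\item[(iii)] If $t$ is a $g$-cut of $T$ and $T(0,t]$ does not end with $P(0,\ell_g]$, then the $g$-flag of $t$ is 1 with probability at most $2^{1-b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three claims hold for $g=0$. We pass from $g$ to $g+1$.

(i) The record of such a $(g+1)$-cut describes $g$-blocks inside the last $(g+1)$-block. Their checks agree by Lemma~\ref{lem:cons}. The preceding $(g+1)$-block contains at least two $g$-blocks, so the flags in the record agree by induction.

(ii) By Lemmas~\ref{lem:sync} and~\ref{lem:cons}, the $g$-blocks of $P$ correspond to $g$-blocks of $T$ with the same signatures and checks. The $g$-flags agree by induction. Hence $c+p$ is a $(g+1)$-cut with the same record as $p$.

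(iii) Let $X'_1,\ldots,X'_{e+1}$ be the $g$-blocks before $t$, and let $t'$ be the cut at which they start. Their signatures spell the rule, so they are small. Suppose some $X'_i$ differs from the block $X_i$ of $P$. Then the flag can be 1 only if these two blocks have the same check, and (\ref{eq:check}) applies. Otherwise $T(0,t']$ does not end with $P(0,\ell_g]$. Then the flag can be 1 only if the $g$-flag of $t'$ is 1, and induction applies. Which case holds does not depend on $r$ and $u$, so the two bounds are not added. \qed
\end{proof}

Suppose $P$ occurs at offset $c$. By Lemmas~\ref{lem:sync} and~\ref{lem:cons}, the $h$-cuts of $T$ in $[c+\ell_h,c+m]$ are exactly $c+p_0,\ldots,c+p_q$. So $c+m$ is a candidate, and by (ii) it is reported.

Now consider a candidate at which $P$ does not end. Then $P(0,\ell_h]$ does not end at its anchor. It is reported only if the anchor has $h$-flag 1, which by (iii) has probability at most $2^{1-b}$. We claim that the flags of all anchors, viewed as functions of $(r,u)$, comprise only $O(n/m)$ different functions. Since $m=\ell_h+q|X|+|Y|$, one of the following cases applies.

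\begin{enumerate}
\item \textbf{Case $\ell_h\ge m/3$.} By Lemma~\ref{lem:size} we have $\sigma_h\ge m/42^2$, so $T$ has only $O(n/m)$ $h$-cuts.

\item \textbf{Case $|Y|\ge m/3$.} For a candidate $t$, the time $t-|Y|$ is an $h$-cut and $(t-|Y|,t]$ contains no $h$-cut. These intervals are therefore disjoint, and there are at most $3n/m$ candidates.

\item \textbf{Case $q|X|\ge m/3$.} If $q=1$, different anchors start different blocks of length at least $m/3$, so there are at most $3n/m$ anchors. Let $q\ge2$. Each anchor starts a block in a run of at least $q$ $h$-blocks equal to $X$, and $T$ has at most $3n/m$ such runs. All but at most two anchors in a run are preceded by two blocks equal to $X$. By (i), all those anchors have the same flag as $p_2$ in $P$. This leaves at most $6n/m+1$ functions.
\end{enumerate}

A union bound over the functions that belong to false candidates gives an error probability of $O(n/m)\cdot2^{1-b}$. This is at most $\epsilon/4$ when $C$ is large enough.

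\subsection{Complexity}

Consider the record of $\ell_{g+1}$ in $P$. The blocks $X_1,\ldots,X_e$ have equal checks by Lemma~\ref{lem:cons}. The $g$-cuts $p_2,\ldots,p_e$ have equal flags by Lemma~\ref{lem:flags} (i) with $S=P$. So both lists in the record have at most three runs, and the same holds for the rule and for the flags on level $h$. This justifies the use of run matchers.

Apart from labels and length bits, level $g<h$ takes $O(b+\lg R_g)$ bits. By Lemma~\ref{lem:size} this sums to $O(\lambda\lg m)$. The length bits fit in the same bound by Lemma~\ref{lem:length}. The top level, the current time, $r$, $u$ and $\phi$ take $O(\lg(n/\epsilon))=O(\lambda+\lg m)$ bits. Each symbol requires polylogarithmically many field operations, which share one work area of this size. This proves Lemma~\ref{lem:match}.

\section{Streamed Patterns}

It remains to build the data structure without storing $P$. This is possible because only one level is under construction at any time.

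\begin{lemma}\label{lem:onepass}
Suppose the construction succeeds and $\phi$ is collision-free. Then the data structure can be built in one pass over $P$ within the bounds of Theorem~\ref{thm:general}. The same pass gives the state that the search has after reading the text $P$.
\end{lemma}

\begin{proof}
At time $\ell_g$ the levels below $g$ are finished, and we keep running the search on them. They supply the $g$-cuts of $P$ and their flags. We store $\sigma_g$, $s_{g-1}$, the flags of the first three $g$-cuts, and the number of $g$-blocks seen. For the first and the current $g$-block we keep the exact length, size, check and fingerprint $\phi$.

We do not yet know $R_g$, but we do not need it. The blocks $X_1,\ldots,X_{e+1}$ are small, so inside them $d_g$ simply counts the $(g-1)$-ticks since the last $g$-cut. The integer that represents a feature does not involve $R_g$. It stays below $D$ even if $g$ turns out to be the top level, because $d_g<m$.

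For the labels from a table we keep all $8k$ bits of $H$ for the two blocks. For the labels without a table we keep one fingerprint of each of the two blocks for every possible rank $j<J$, using the parent that this rank would give. This takes $O(\sum_{j<J}w_j)$ bits, which is within the bound. The actual rank does not depend on the randomness of these fingerprints.

When a block ends and differs from the first, we have reached $\ell_{g+1}$. We now know $e$, $s_g$, $R_g$ and $\Delta_g$. If the level is stretched, we draw $\theta$ and obtain the length bits of the two blocks from their lengths. We fix the label function and discard the unused label data. The signatures, checks and flags seen on level $g$ so far are all known, so we can initialize its run matchers. Level $g+1$ then starts and reuses the work area.

When $P$ ends, the level under construction is $h$. The information kept for it gives $q$, $\phi(X)$, $\phi(Y)$ and the flags of the top level. \qed
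\end{proof}

If a failure or a collision would make the algorithm exceed its space bound, it gives up. There are four sources of error: ambiguous blocks, labels, collisions of $\phi$, and false reports. Each has probability at most $\epsilon/4$. This completes the proof of Theorem~\ref{thm:general}.

\subsection{Periods}

We finish with the proof of Theorem~\ref{thm:period}. Let $S$ be the stream, $m=\lfloor n/3\rfloor$ and $P=S(0,m]$. By Lemma~\ref{lem:onepass} we can build the data structure for $P$ and then continue reading, which searches for $P$ in $S$ itself. We use $\epsilon=1/6$. Let $c$ be the least offset in $[1,m]$ at which $P$ occurs.

Suppose the shortest period $p$ of $S$ is at most $m$. Then $c$ exists and $c\le p$. The prefix $S(0,m+c]$ has periods $c$ and $p$ and length at least $c+p$. By the theorem of Fine and Wilf \cite{FW} it has period $\gcd(c,p)$. This number divides $p$, so it is a period of all of $S$, and hence $c=p$.

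It therefore suffices to test whether $c$ exists and is a period of $S$. We learn $c$ at time $c+m$, and we compute $\phi(S(0,c])$ from $\phi(S(0,c+m])$ and $\phi(P)$. At time $n-c\ge c+m$ we record $\phi(S(0,n-c])$. At the end of the stream we compute $\phi(S(c,n])$ and compare the two. This adds $O(\lg n)$ bits and proves Theorem~\ref{thm:period}.

\end{document}
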